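\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\gr}{gr}
\newcommand{\St}{\mathrm{St}}
\newcommand{\oST}{\overline{\mathrm{ST}}}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cU}{\mathcal U}
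\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}\newcommand{\cI}{\mathcal I}
\newcommand{\bG}{\mathbb G}\newcommand{\bA}{\mathbb A}
\newcommand{\bZ}{\mathbb Z}\newcommand{\fm}{\mathfrak m}

\begin{document}

\title{Existence of moduli spaces without finiteness hypotheses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a quasi-compact and quasi-separated algebraic stack with affine stabilizers has a separated adequate moduli space if and only if it satisfies a single valuative criterion. The stack need not be noetherian or of finite type over a base, its diagonal need not be separated, and the characteristic is arbitrary. This extends the existence theorem of Alper, Halpern-Leistner and Heinloth, whose two conditions we show to be insufficient in this generality. We also give necessary and sufficient conditions for non-separated moduli spaces and for stacks that are not quasi-compact.
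\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

One of the first questions about an algebraic stack $\cX$ is whether it is well approximated by an algebraic space. If $\cX$ has finite inertia, the answer is the Keel--Mori theorem \cite{KM}. That theorem was first proved for stacks of finite type over a noetherian base, but work of Conrad \cite{Con} and Rydh \cite{Ryd13} showed that these assumptions are superfluous.

For automorphism groups of positive dimension the appropriate notions are Alper's good moduli spaces \cite{Alp13} and adequate moduli spaces \cite{Alp14}, which coincide in characteristic $0$. The basic existence theorem is due to Alper, Halpern-Leistner and Heinloth \cite[Thm.~A]{AHH}. It concerns stacks with affine stabilizers and separated diagonal that are finitely presented over a noetherian base of characteristic $0$. Such a stack has a separated good moduli space exactly when it is $\Theta$-reductive and \textsf{S}-complete. Their version in other characteristics assumes that $\cX$ is locally reductive \cite[Thm.~5.4]{AHH}, and their version for non-separated moduli spaces assumes that the diagonal is affine \cite[Thm.~4.1]{AHH}. See \cite{AH26} for a recent survey.

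Much of the surrounding theory has been freed of finiteness hypotheses \cite{AHHR,Ryd23}. For the existence theorem there is an obstacle: as stated, it is false for stacks that are not of finite type (Example~\ref{E:irrational}). Our main result identifies the correct condition. Of the hypotheses listed above it keeps only the affine stabilizers.

\begin{thmx}\label{T:A}
Let $\cX$ be a quasi-compact and quasi-separated algebraic stack with affine stabilizers.
\begin{enumerate}
\item $\cX$ admits a separated adequate moduli space if and only if every modification in $\cX$ is elementary (Definition~\ref{D:mod}).
\item $\cX$ admits an adequate moduli space if and only if every inertial or isotrivial modification in $\cX$ is elementary.
\end{enumerate}
\end{thmx}

We explain the terms informally. A \emph{modification} consists of two families with the same generic fiber, over valuation rings $V\subset W$ of one algebraically closed field. It is \emph{elementary} if both families come from a single family over the quotient of an affine scheme by a torus. For $V=W$ this is a form of \textsf{S}-completeness in which tori of any rank are allowed. The case $V\ne W$ takes over the role of $\Theta$-reductivity. Inertial modifications are given by an automorphism of the generic fiber of one family, and isotrivial ones by an isotrivial degeneration of the generic fiber.

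For stacks of finite type, the same proof gives criteria in terms of the test stacks $\Theta_R$ and $\oST_R$ of \cite{AHH}. The conditions $(\Theta)$ and (S) ask only for the \emph{existence} of the fillings in $\Theta$-reductivity and \textsf{S}-completeness, after a ramified cover. Condition (I) is the special case of (S) in which the two families are equal.

\begin{thmx}\label{T:B}
Let $\cX$ be an algebraic stack with affine stabilizers, of finite presentation over a noetherian algebraic space $S$. Then $\cX$ admits an adequate moduli space if and only if it satisfies $(\Theta)$ and \textup{(I)} (Definition~\ref{D:dvr}). It admits one that is separated over $S$ if and only if it satisfies $(\Theta)$ and \textup{(S)}. In the latter case the moduli space is proper over $S$ if and only if $\cX\to S$ is universally closed.
\end{thmx}

Quasi-compactness cannot simply be dropped \cite[Rem.~5.5]{AHH}, but we can say exactly what replaces it.

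\begin{thmx}\label{T:C}
Both parts of Theorem~\ref{T:A} hold for every quasi-separated algebraic stack with affine stabilizers, provided that the following is added to the valuative conditions: for every quasi-compact open substack $\cU$, some quasi-compact open substack contains all degenerations (Definition~\ref{D:deg}) of points of $\cU$.
\end{thmx}

A stack with a separated adequate moduli space is automatically quasi-separated. The remaining hypothesis, on the stabilizers, cannot be removed: without it the criterion is no longer necessary (Example~\ref{E:antiaffine}). We do not know whether it remains sufficient.

\subsubsection*{Applications}
We deduce that the existence of an adequate moduli space passes to noetherian approximations (Corollary~\ref{C:approx}). We also deduce that the existence of a separated one descends along integral surjections (Corollary~\ref{C:chevalley}).

\subsubsection*{Methods and earlier work}
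The point of our criterion is that it is inherited by noetherian approximations. We prove this with ultraproducts of valuation rings, a tool used for similar purposes in \cite{BM}. For stacks of finite type we shrink \'etale charts and glue their moduli spaces, following the strategy of \cite{KM,AFS,AHH}. The idea of lifting a filling to a chart is taken from \cite[\S5.3]{AHH}, and the link between \textsf{S}-completeness and Cartan decompositions from \cite{AHH21}. Since our charts are not separated over $\cX$, we replace Zariski's main theorem and Luna's fundamental lemma by an argument with \'etale sheaves.

In residue characteristic $0$ the charts are supplied by Alper, Hall and Rydh \cite{AHR}. Otherwise we need their theorem for geometrically reductive stabilizers, which is stated as a conjecture in \cite[Conj.~6.15]{AH26}. We prove it in the appendix, by combining their method with vanishing theorems of van der Kallen.

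\section{Preliminaries}

We follow the conventions of \cite{Stacks}, so diagonals are not assumed to be separated. We abbreviate ``quasi-compact and quasi-separated'' to qcqs. Geometric points are defined over algebraically closed fields. We write $\cG_x$ for the residual gerbe of a point $x$ of a quasi-separated stack \cite[Thm.~B.2]{Ryd11}. A valuation ring with algebraically closed fraction field is henselian with algebraically closed residue field, so points with values in it lift along smooth surjections.

\subsection{Reminder on adequate moduli spaces}
A qcqs morphism $\pi\colon\cX\to X$ to an algebraic space is an \emph{adequate moduli space} if $\cO_X=\pi_*\cO_\cX$ and if, for every surjection $\mathcal A\to\mathcal B$ of quasi-coherent algebras, each local section of $\pi_*\mathcal B$ locally has a power that lifts to $\pi_*\mathcal A$. If $\cX$ is quasi-separated, then so is $X$. We use the following facts.
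\begin{enumerate}
\item[(M1)] The map $\pi$ is surjective and universally closed, and disjoint closed subsets have disjoint images. In particular, if $X$ is local, then $\cX$ has a unique closed point.
\item[(M2)] The notion is stable under flat base change and \'etale local on $X$. For any $\Spec V\to X$, the stack $\cX_V=\cX\times_X\Spec V$ has an adequate moduli space, which maps to $\Spec V$ by an integral universal homeomorphism.
\item[(M3)] A stack that is affine over $\cX$ (resp.\ closed in $\cX$) has an adequate moduli space that is affine (resp.\ integral) over $X$. The stack $[\Spec A/\GL_n]$ has the adequate moduli space $\Spec A^{\GL_n}$, which is of finite type over a noetherian base if the stack is.
\item[(M4)] The map $\pi$ is universal for maps to algebraic spaces.
\item[(M5)] Suppose that $X$ is the spectrum of a henselian local ring. Let $\mathcal C\subset\cX$ be a non-empty closed substack and let $\cE\to\cX$ be representable and \'etale. Then the restriction map on sections $\Gamma(\cX,\cE)\to\Gamma(\mathcal C,\cE)$ is bijective.
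\end{enumerate}
For (M1)--(M3) see \cite[\S\S5, 6, 9]{Alp14}; the proofs do not use separatedness of the diagonal. For (M4) and (M5) see \cite[\S3]{AHR}.

A closed subgroup scheme $G\subset\GL_n$ over a field $k$ is \emph{geometrically reductive} if $BG\to\Spec k$ is an adequate moduli space. This holds if and only if $\GL_n/G$ is affine, and if and only if $(G_{\bar k})_{\rm red}$ has trivial unipotent radical \cite[\S9]{Alp14}.

\subsection{Degenerations}
\begin{defn}\label{D:deg}
Let $v\in\cX(k)$ be a geometric point of a quasi-separated stack. A \emph{degeneration} of $v$ consists of a valuation ring $W\supset k$ with algebraically closed fraction field $K$, a point $\eta\in\cX(W)$ and an isomorphism $v_K\simeq\eta_K$. Its \emph{limit} is the image of the closed point of $\Spec W$ in $|\cX\times\Spec k|$.
\end{defn}

Specializations are realized by valuation rings, so the limits are exactly the points in the closure of $v$ in $\cX\times\Spec k$. A rational point of a quasi-separated algebraic space over $k$ is a closed immersion, so degenerations in a quasi-separated algebraic space are constant. Thus, if $\cX$ has an adequate moduli space, every degeneration of $v$ factors through the geometric fiber $\cF_v=\cX\times_X\Spec k$. By (M1) and (M2) this fiber has a unique closed point, and that point is a limit of $v$.

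\subsection{Reminder on approximation and local structure}

\begin{thm}[{\cite{Ryd23}, \cite[Thm.~2.8]{HR15}}]\label{T:approx}
A qcqs algebraic stack $\cX$ over a ring $\Lambda$ is the limit of a directed system of stacks $\cX_\lambda$ of finite presentation over $\Lambda$, with affine transition maps. For any such system, if $\cX$ has affine stabilizers, then so does $\cX_\lambda$ for large $\lambda$.
\end{thm}

A \emph{quotient chart} at $x\in|\cX|$ is an \'etale morphism $\cY=[\Spec A/\GL_n]\to\cX$ together with a point $y$ over $x$ such that $\cG_y\to\cG_x$ is an isomorphism.

\begin{thm}\label{T:charts}
Let $\cX$ be of finite presentation over a quasi-separated algebraic space $S$, with affine stabilizers. Let $x\in|\cX|$ lie over $s\in|S|$, with $\kappa(x)/\kappa(s)$ finite. If the stabilizer of $x$ is geometrically reductive, then there is a quotient chart at $x$.
\end{thm}

If $\kappa(s)$ has characteristic $0$, this is \cite[Thm.~1.1]{AHR}. The remaining case is proved in Appendix~\ref{S:app}. Quotient charts need not be representable, which we remedy as follows.

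\begin{lem}\label{L:rigidify}
A quotient chart $(\cY,y)\to(\cX,x)$ of a quasi-separated stack factors as an \'etale gerbe $(\cY,y)\to(\cU,u)$ followed by a representable \'etale morphism $(\cU,u)\to(\cX,x)$. The stack $\cU$ is qcqs, it has the adequate moduli space $\Spec A^{\GL_n}$, and $\cG_u\simeq\cG_x$.
\end{lem}

\begin{proof}
For a scheme $T\to\cX$, the stack $\cY_T$ is \'etale over $T$, so its inertia is \'etale. Hence it is a gerbe over its sheaf of isomorphism classes, and this sheaf is an algebraic space \'etale over $T$ \cite[Tag 06QJ]{Stacks}. These spaces are compatible with base change and define $\rho\colon\cY\to\cU$.

The stack $\cY\times_\cU\cY$ is covered by its diagonal, so it is a quasi-compact open substack of $\cY\times_\cX\cY$. Thus $\cU$ is qcqs. The functor $\rho^*$ is exact and preserves global sections, so the assertion on the moduli space follows from the one for $\cY$. Finally, $\cG_u\to\cG_x$ is representable and \'etale, has a section and has connected source, so it is an isomorphism.
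\end{proof}

\section{A valuative criterion for stacks}

\subsection{Elementary modifications}

\begin{defn}\label{D:mod}
A \emph{modification} in an algebraic stack $\cX$ consists of valuation rings $V\subset W$ with the same algebraically closed fraction field $K$, points $\xi\in\cX(V)$ and $\eta\in\cX(W)$, and an isomorphism $\phi\colon\xi_K\simeq\eta_K$. It is
\begin{enumerate}
\item \emph{inertial} if $V=W$ and $\xi=\eta$;
\item \emph{isotrivial} if $\xi_W$ is isomorphic to the pull-back of a $k$-point of $\cX$, for some algebraically closed subfield $k\subset W$;
\item \emph{elementary} if it is isomorphic to the image of a modification under some morphism $[\Spec B/T]\to\cX$, where $B$ is a ring and $T=\bG_m^n$.
\end{enumerate}
We write $\xi(0)$ for the restriction of $\xi$ to the residue field of $V$.
\end{defn}

\begin{rem}\label{R:universal}
The stack in (3) can be made explicit. Let $M$ be the character group of $T$. A modification in $[\Spec B/T]$ is given by a $V$-point $b$ of $\Spec B$ and an element $t\in T(K)$ such that $t\cdot b$ is a $W$-point. The orbit map of $b$ sends $B$ into the graded ring
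\[
B_t=\bigoplus_{m\in M}(V\cap t^{-m}W)\,\chi^m\subset V[M].
\]
So an elementary modification is the image of the modification given by the points $1$ and $t$ under a morphism
\begin{equation}\label{E:Z}
h\colon\cZ=[\Spec B_t/T]\longrightarrow\cX.
\end{equation}
The stack $\cZ$ has the good moduli space $\Spec V$. Its unique closed point lies in the closed fiber and is therefore a limit of the point $1$ of that fiber. Consequently, \emph{$h$ factors through every open substack of $\cX$ that contains all degenerations of $\xi(0)$.}

If $V=W$, $T=\bG_m$ and $t\in V$, then $B_t=V[x,y]/(xy-t)$. This is the ring that defines the elementary modifications of \cite{AHH}.
\end{rem}

\begin{ex}\label{E:composite}
Let $V_0$ be a valuation ring with algebraically closed fraction field $k$. Let $\xi_0\in\cX(V_0)$, and let $\eta\in\cX(W)$ be a degeneration of its generic point. Extend $V_0$ to a valuation ring of the residue field of $W$, and let $V\subset W$ be the preimage of that ring. Then $V$ is a valuation ring dominating $V_0$, and $(\xi_0)_V$ and $\eta$ form an isotrivial modification.
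\end{ex}

\begin{lem}\label{L:affine}
\begin{enumerate}
\item If $\cY\to\cX$ is affine, then a modification in $\cY$ is elementary if and only if its image in $\cX$ is elementary.
\item Every modification in $[\Spec A/\GL_n]$ is elementary.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) holds because $[\Spec B/T]\times_\cX\cY$ is again the quotient of an affine scheme by $T$. By (1), it suffices to prove (2) for $B\GL_n$. There a modification is given by a matrix $g\in\GL_n(K)$. An entry of minimal $V$-valuation can be used to clear its row and column by operations over $V$. By induction $g\in\GL_n(V)\,T(K)\,\GL_n(V)$, where $T$ is the diagonal torus. Since $V\subset W$, the modification comes from $BT$.
\end{proof}

\subsection{Conditions over discrete valuation rings}
For a DVR $R$ with uniformizer $\varpi$ and fraction field $K$, recall from \cite{AHH} the stacks
\[
\Theta_R=[\bA^1_R/\bG_m],\qquad \oST_R=[\Spec(R[x,y]/(xy-\varpi))/\bG_m],
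\]
where $x$ and $y$ have weights $1$ and $-1$. Each has the good moduli space $\Spec R$ and a unique closed point $0$. A map $\Theta_R\smallsetminus0\to\cX$ consists of an $R$-point and a map $\Theta_K\to\cX$, identified over $\Spec K$. A map $\oST_R\smallsetminus0\to\cX$ is a triple $(\xi,\eta,\phi)$ of two $R$-points and an isomorphism over $K$.

\begin{defn}\label{D:dvr}
For a stack $\cX$ over $S$ we consider the following conditions, for all DVRs $R$ over $S$ and all morphisms over $S$.
\begin{enumerate}
\item[$(\Theta)$] Every map $\Theta_R\smallsetminus0\to\cX$ extends over $0$, after an extension of DVRs and composition with a power map $\Theta\to\Theta$, $z\mapsto z^m$, $m\geq1$.
\item[(S)] Every triple $(\xi,\eta,\phi)$ comes from a map $\oST_{R'}\to\cX$, after an extension of DVRs $R\subset R'$.
\item[(I)] Condition (S) holds for the triples with $\xi=\eta$.
\end{enumerate}
\end{defn}

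The next argument is that of \cite[Prop.~3.47]{AHH}.

\begin{prop}\label{P:reductive}
Let $\cX$ be quasi-separated with affine stabilizers. If all inertial modifications are elementary, or if \textup{(I)} holds, then the closed points of $\cX$ have geometrically reductive stabilizers.
\end{prop}

\begin{proof}
Let $G$ be the stabilizer of a closed point over an algebraically closed field $k$, and suppose that it is not geometrically reductive. Choose $\bG_a$ in the unipotent radical of $G_{\rm red}$. Then $G/\bG_a$ is affine, so $B\bG_{a,k}\to BG\to\cX$ is affine.

Consider the automorphism $\varpi^{-1}$ of the generic fiber of the trivial $\bG_a$-torsor over $k[\![\varpi]\!]$. Under either hypothesis, it defines an elementary modification in $\cX$ over some valuation ring $V$ dominating $k[\![\varpi]\!]$. By Lemma~\ref{L:affine} it is elementary in $B\bG_{a,k}$. But every $\bG_a$-torsor on $[\Spec B/T]$ is trivial. Hence $\varpi^{-1}\in V$, a contradiction.
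\end{proof}

\subsection{Passage to the limit}
Let $\cX=\varprojlim\cX_\lambda$, where the $\cX_\lambda$ are of finite presentation over $\bZ$ and the transition maps are affine. We may assume that there is a smallest index $0$.

\begin{prop}\label{P:ultra}
Suppose that for each $\lambda$ we are given a modification $\mathbf m_\lambda=(V_\lambda,W_\lambda,\xi_\lambda,\eta_\lambda,\phi_\lambda)$ in $\cX_\lambda$. Then there is a modification $\mathbf m=(V,W,\xi,\eta,\phi)$ in $\cX$ with the following properties.
\begin{enumerate}
\item If all $\mathbf m_\lambda$ are inertial, or all are isotrivial, or all have $V_\lambda=W_\lambda$, then $\mathbf m$ has the same property.
\item Let $\cU\subset\cX_0$ be open. If all $\xi_\lambda$ map into $\cU$, then so does $\xi$. If no $\eta_\lambda$ maps into $\cU$, then neither does $\eta$.
\item If $\mathbf m$ is elementary, then some $\mathbf m_\lambda$ is elementary.
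\end{enumerate}
\end{prop}

\begin{proof}
Choose an ultrafilter on the index set that contains all the sets $\{\lambda\geq\mu\}$. Let $R_\lambda$ be strictly henselian local rings. Their ultraproduct $R$ is again such a ring. We claim that for a stack $\cY$ of finite presentation over $\bZ$, the groupoid $\cY(R)$ is the ultraproduct of the groupoids $\cY(R_\lambda)$, functorially in $\cY$ and in the rings.

For an affine scheme this holds because a point is a solution of finitely many polynomial equations. For a scheme it follows from a finite affine cover, since the rings are local. For algebraic spaces, and then for stacks, choose a smooth presentation $Y_1\rightrightarrows Y_0$ of finite presentation. The groupoid of points in any strictly henselian local ring $R'$ is then equivalent to $Y_1(R')\rightrightarrows Y_0(R')$, and the claim follows.

Let $V\subset W$ be the ultraproducts of the rings $V_\lambda\subset W_\lambda$. They are valuation rings with a common algebraically closed fraction field. For each $\mu$, the images of the $\mathbf m_\lambda$ with $\lambda\geq\mu$ define a modification in $\cX_\mu$ over $V\subset W$. These are compatible and define $\mathbf m$. Parts (1) and (2) follow from the claim; in the isotrivial case one uses the ultraproduct of the fields $k_\lambda$.

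Suppose that $\mathbf m$ comes from $[\Spec B/T]\to\cX$. As $\cX_0$ is of finite presentation, the map to $\cX_0$ factors through $[\Spec B'/T]$ for a finitely generated graded subring $B'\subset B$. Apply the claim to $[\Spec B'/T]\to\cX_0$. It shows that for almost all $\lambda$, the image of $\mathbf m_\lambda$ in $\cX_0$ comes from $[\Spec B'/T]$. Since $\cX_\lambda\to\cX_0$ is affine, these $\mathbf m_\lambda$ are elementary by Lemma~\ref{L:affine}.
\end{proof}

\begin{cor}\label{C:limit}
If all modifications (resp.\ all inertial ones, resp.\ all isotrivial ones) in $\cX$ are elementary, then the same holds in $\cX_\lambda$ for large $\lambda$.
\end{cor}

\begin{proof}
By Proposition~\ref{P:ultra} the property holds for some $\lambda$. By Lemma~\ref{L:affine} it then holds for all larger indices.
\end{proof}

\subsection{Examples}
We work over an algebraically closed field $k$ of characteristic $0$.

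\begin{ex}[$\Theta$-reductivity and \textsf{S}-completeness do not suffice]\label{E:irrational}
Let $P=\{(a,b)\in\bZ^2: a+b\sqrt2\geq0\}$ and $\cY=[\Spec k[P]/\bG_m^2]$. This stack has two points: an open point $\Spec k$ and a closed point $o$. The stack
\[
\cX=(\cY\times\bA^1)\smallsetminus\{(o,0)\}
\]
is quasi-compact and has affine diagonal.

No non-zero cocharacter is non-negative on $P$. Hence for a field $\kappa$, every map $\Theta_\kappa\to\cY\times\bA^1$ sends both points of $\Theta_\kappa$ to the same point. A map from $\Theta_R\smallsetminus0$ or $\oST_R\smallsetminus0$ to $\cX$ has a unique filling in $\cY\times\bA^1$, because this stack is affine over $B\bG_m^2$. In both test stacks, $0$ is the closed point of a copy of $\Theta_\kappa$. So the filling lands in $\cX$, and $\cX$ satisfies both conditions of \cite{AHH} for all DVRs.

Suppose that $\pi\colon\cX\to X$ is a good moduli space. The image of the closed subset $\{o\}\times\bG_m$ is closed in $X$. Its preimage in the open substack $\Spec k\times\bA^1$ contains $\bG_m$. It does not contain $0$, because $\cX\to\bA^1$ factors through $X$. This is a contradiction.
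\end{ex}

\begin{ex}[Power maps are needed in $(\Theta)$]
Let $R=k[\![\varpi]\!]$, and let $H\subset\mu_{2,R}$ be the open subgroup obtained by deleting $-1$ from the special fiber. The group $G=\bG_{m,R}/H$ is not separated. The map $BG\to\Spec R$ is a good moduli space, because $B\bG_{m,R}$ is a gerbe over $BG$. A generator of the cocharacter group of $G_K=\bG_m/\mu_2$ does not extend over $R$, although its square does. So $BG$ is not $\Theta$-reductive.
\end{ex}

\begin{ex}[Affine stabilizers are needed]\label{E:antiaffine}
Let $0\to\bG_a\to G\to E\to0$ be the universal vector extension of an elliptic curve. Since $\cO(G)=k$, all representations of $G$ are trivial, and $BG\to\Spec k$ is a good moduli space.

Suppose that the inertial modification given by $\varpi^{-1}\in\bG_a(K)$, over the absolute integral closure of $k[\![\varpi]\!]$, were elementary. We can take $B$ finitely generated over $k$ in Definition~\ref{D:mod}. Then all the data are defined over a finite extension $R$ of $k[\![\varpi]\!]$. Up to $T(R)$, the element $t$ is the value of a cocharacter at a uniformizer, so the modification comes from a $G$-torsor on $\oST_R$. The associated $E$-torsor has a section away from $0$. This section extends, since rational maps from regular schemes to abelian varieties extend. So the $\bG_a$-torsor on $\oST_R\smallsetminus0$ given by $\varpi^{-1}$ extends to $\oST_R$. It is then trivial, which is absurd.
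\end{ex}

\section{Existence of adequate moduli spaces}

In this section we show that the conditions in Theorems~\ref{T:A} and~\ref{T:B} are sufficient. Necessity is the subject of the next section. Until \S\ref{S:proof}, all stacks called $\cX,\cY,\cU,\cE$ are of finite presentation over a noetherian algebraic space.

\subsection{\'Etale maps and fibers of moduli spaces}

\begin{defn}
A representable \'etale morphism $f\colon\cU\to\cX$ is \emph{strong} if
\begin{enumerate}
\item[(i)] it is bijective on the automorphism groups of all geometric points, and
\item[(ii)] for every geometric point $v$ of $\cU$, every degeneration of $f(v)$ lifts to a degeneration of $v$.
\end{enumerate}
\end{defn}

Both properties are stable under base change. Property (ii) plays the role of $\Theta$-surjectivity in \cite{AHH}.

\begin{lem}\label{L:sheaf}
Let $\pi\colon\cY\to Y$ be an adequate moduli space and let $\cE\to\cY$ be representable and \'etale. For a geometric point $v$ of $\cY$, let $\cE_v$ be its set of lifts to $\cE$.
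\begin{enumerate}
\item There are an algebraic space $E$ \'etale over $Y$ and an \'etale $\cY$-morphism $\varepsilon\colon\cY\times_YE\to\cE$ whose fiber at each $v$ is the evaluation map $\Gamma(\cF_v,\cE)\to\cE_v$.
\item Let $\cE^\circ\subset\cE$ be the open image of $\varepsilon$, and assume that $\cE\to\cY$ satisfies \textup{(i)}. Then the following are equivalent for $e\in\cE_v$:
\begin{enumerate}
\item[(a)] $e$ lies in $\cE^\circ$;
\item[(b)] every degeneration of $v$ lifts to a degeneration of $e$;
\item[(c)] some degeneration of $v$ whose limit is the closed point of $\cF_v$ lifts to a degeneration of $e$.
\end{enumerate}
\end{enumerate}
\end{lem}

\begin{proof}
(1) The sheaf $Y'\mapsto\Gamma(\cY\times_YY',\cE)$ on the small \'etale site of $Y$ is represented by an algebraic space $E$ \'etale over $Y$. Let $\varepsilon$ be the evaluation map. The stalk at $\pi(v)$ is the set of sections over the base change of $\cY$ to the strict henselization of $Y$. By (M2) and (M5), this is the set of sections over the closed fiber. The map from $\cF_v$ to that fiber is faithfully flat and quasi-compact with geometrically connected fibers, so the stalk is $\Gamma(\cF_v,\cE)$.

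(2) If (a) holds, there is a section over $\cF_v$ through $e$. This gives (b), since degenerations of $v$ factor through $\cF_v$. Clearly (b) implies (c).

Assume (c), with degeneration $\eta$ and lift $\tilde\eta$. The closed point $z$ of $\cF_v$ is rational, as $\cF_v$ is of finite type. By (i), the restriction of $\cE$ to $B\Aut(z)$ is a disjoint union of sections. By (M5), the one that contains the limit of $\tilde\eta$ extends to a section $\sigma$ over $\cF_v$. The two lifts $\sigma\circ\eta$ and $\tilde\eta$ agree at the closed point. They therefore agree everywhere, because $\cE\to\cY$ is \'etale. Thus $\sigma(v)=e$.
\end{proof}

\begin{prop}\label{P:glue}
Let $f\colon\cU\to\cX$ be strong and surjective, and let $\pi\colon\cU\to U$ be an adequate moduli space. Then $\cX$ has an adequate moduli space $X$, and $U\to X$ is \'etale and surjective.
\end{prop}

\begin{proof}
The projections $p,q\colon\cR=\cU\times_\cX\cU\to\cU$ are strong. We regard $\cR$ as a stack over $\cU$ via $p$. Let $\cF$ be the fiber of $\pi$ over a geometric point $\Spec k\to U$, let $z$ be its closed point, and let $\sigma\in\Gamma(\cF,\cR)$. Every $k$-point of $\cF$ has $z$ as a limit, so $\pi q\sigma$ takes a single value $c(\sigma)\in U(k)$ on $k$-points. We claim that $\sigma$ is determined by $c(\sigma)$.

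Let $z'$ be the closed point of the fiber over $c(\sigma)$. Choose a degeneration of $q\sigma(z)$ with limit $z'$, and lift it along $q$ to a degeneration $\eta$ of $\sigma(z)$. Then $p\eta$ is a degeneration of $z$, so it factors through $B\Aut(z)$. Over this gerbe $\cR$ is a disjoint union of sections, so $\eta$ factors through $\sigma(B\Aut(z))$. It follows that $q\sigma(z)\simeq z'$. Thus $\sigma(z)$ is given by an isomorphism $f(z)\simeq f(z')$. Two such isomorphisms differ by an automorphism of $f(z')$, and this lifts to $z'$ by (i). So they define the same element of $\cR_z$. A section over $\cF$ is determined by its value at $z$, which proves the claim.

By the claim, $\Gamma(\cF,\cR)\to\cR_v$ is injective for all $v\in\cF(k)$. It is surjective by Lemma~\ref{L:sheaf}(2). By Lemma~\ref{L:sheaf}(1), $p$ is therefore the base change of an \'etale morphism $\bar p\colon R\to U$, and $\cR\to R$ is an adequate moduli space. By symmetry and (M4), $q$ is the base change of an \'etale morphism $\bar q\colon R\to U$ from the same space. Hence $R\times_{\bar q,U,\bar p}R$ is the adequate moduli space of $\cR\times_{q,\cU,p}\cR$, and by (M4) the groupoid structure descends to $R\rightrightarrows U$.

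The map $R\to U\times U$ is unramified, and by the claim it is injective on geometric points. So it is a monomorphism, and $X=U/R$ is an algebraic space. The map $\cU\to X$ descends to $\cX\to X$. The morphism $\cU\to\cX\times_XU$ is an isomorphism, since its pull-back along $\cU\to\cX$ is the isomorphism $\cR\to\cU\times_UR$. We conclude by (M2).
\end{proof}

\subsection{Shrinking charts}

\begin{lem}\label{L:lift}
Let $f\colon(\cU,u)\to(\cX,x)$ be representable and \'etale, with $x$ closed and $\cG_u\simeq\cG_x$. Let $\cZ$ be a stack whose adequate moduli space is the spectrum of a henselian local ring, and let $h\colon\cZ\to\cX$ have $x$ in its image. Then $h$ has a lift $\tilde h\colon\cZ\to\cU$ with the following property. For every map $a\colon T\to\cZ$ from a local scheme, any lift of $ha$ that sends the closed point to $u$ is isomorphic, as a lift, to $\tilde ha$.
\end{lem}

\begin{proof}
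On the reduced closed substack $h^{-1}(x)$, the map $h$ factors through $\cG_x\simeq\cG_u$. By (M5) this partial lift extends to a lift $\tilde h$. The two lifts of $ha$ agree at the closed point, since $\cG_u\to\cX$ is a monomorphism. As $f$ is \'etale, they agree on $T$.
\end{proof}

\begin{prop}\label{P:shrink}
Suppose that $\cX$ has affine stabilizers and that either
\begin{enumerate}
\item[(H1)] all inertial and all isotrivial modifications are elementary, or
\item[(H2)] $\cX$ satisfies $(\Theta)$ and \textup{(I)}.
\end{enumerate}
Then every closed point $x$ lies in the image of a strong morphism $\cU\to\cX$ such that $\cU$ has an adequate moduli space of finite type.
\end{prop}

\begin{proof}
By Proposition~\ref{P:reductive} and Theorem~\ref{T:charts}, there are quotient charts at all closed points. Let $f\colon(\cU,u)\to(\cX,x)$ be as in Lemma~\ref{L:rigidify}, with moduli space $\pi\colon\cU\to U$. The point $u$ is closed. By (M1), if $N\subset|\cU|$ and $u\notin\overline N$, we can avoid $N$ by replacing $U$ with a neighborhood of $\pi(u)$ and $\cU$ with its preimage. On the other hand, if $N$ is constructible and $u\in\overline N$, there are a DVR $R$ and a map
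\begin{equation}\label{E:arc}
\tilde\xi\colon\Spec R\to\cU\quad\text{with generic point in $N$ and closed point $u$.}
\end{equation}
In that situation we write $\xi=f\tilde\xi$, and we let $k$ be an algebraic closure of the fraction field of $R$.

\smallskip\noindent\emph{Step 1: automorphisms.}
The map of inertia stacks $I_\cU\to\cU\times_\cX I_\cX$ is an open immersion. Let $N\subset|\cU|$ be the image of its complement, which is constructible. Suppose that \eqref{E:arc} exists. Then $\xi_k$ has an automorphism $\phi$ that does not lift to $\tilde\xi_k$.

After an extension of $R$, the triple $(\xi,\xi,\phi)$ comes from a map $h\colon\cZ\to\cX$. Here $\cZ$ is as in \eqref{E:Z} in case (H1), and $\cZ=\oST_{R'}$ with $R'$ complete in case (H2). The lift $\tilde h$ of Lemma~\ref{L:lift} restricts to $\tilde\xi$ along both sections of $\cZ$. It therefore carries the generic isomorphism between the sections to a lift of $\phi$. This is a contradiction. After shrinking, we may thus assume that $f$ satisfies (i).

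\smallskip\noindent\emph{Step 2: degenerations.}
Let $\cY\to\cX$ be a surjective finite disjoint union of quotient charts. Put $\cE=\cU\times_\cX\cY$, and define $\cE^\circ$ by applying Lemma~\ref{L:sheaf} to $\cE\to\cY$. Now let $N\subset|\cU|$ be the image of $\cE\smallsetminus\cE^\circ$, which is constructible. Suppose that \eqref{E:arc} exists. Then there is a $k$-point $e$ of $\cE\smallsetminus\cE^\circ$ over $\tilde\xi_k$. Let $v$ be its image in $\cY$ and let $z$ be the closed point of $\cF_v$.

In case (H1), choose a degeneration $\eta$ of $v$ with limit $z$, and a valuation ring of $k$ dominating $R$. By Example~\ref{E:composite}, $\xi$ and the image of $\eta$ form an isotrivial modification in $\cX$. It comes from a map $h$ as in \eqref{E:Z}. By Lemma~\ref{L:lift}, $h$ has a lift to $\cU$ extending $\tilde\xi$. Restricting this lift to $\Spec W$, we see that $\eta$ lifts to a degeneration of $e$.

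In case (H2), the Hilbert--Mumford criterion \cite[Thm.~4.2]{Kempf} gives a map $\Theta_k\to\cF_v$ with $1\mapsto v$ and $0\mapsto z$. After an extension of $R$, the composite map to $\cY$ and the point $e$ are defined over the fraction field $K$. Together with $\xi$ they give a map $\Theta_R\smallsetminus0\to\cX$. After a further extension and a power map, $R$ is complete and this map extends to $\Theta_R$. By Lemma~\ref{L:lift}, the extension has a lift to $\cU$ extending $\tilde\xi$. Hence $\Theta_K\to\cY$ lifts to $\cE$ with $1\mapsto e$. So again, after enlarging $k$, a degeneration of $v$ with limit $z$ lifts to a degeneration of $e$.

In both cases Lemma~\ref{L:sheaf} gives $e\in\cE^\circ$, a contradiction. So there is a neighborhood $U'$ of $\pi(u)$ such that $\cU'=\pi^{-1}(U')$ is disjoint from $N$.

\smallskip\noindent\emph{Step 3: $\cU'\to\cX$ satisfies \textup{(ii)}.}
Let $u'\in\cU'(k)$ be any geometric point and let $\eta\in\cX(W)$ be a degeneration of $f(u')$. Lift $\eta$ to $\eta'\in\cY(W)$. The generic point of $\eta'$ is a geometric point of $\Spec k\times_\cX\cY$. This stack is \'etale over $k$, so the point is defined over $k$. Thus $\eta'$ is a degeneration of some $v\in\cY(k)$, and $u'$ and $v$ define a point $e\in\cE(k)$. Since $u'\notin N$, we have $e\in\cE^\circ$. So $\eta'$ lifts to a degeneration of $e$, and $\eta$ lifts to a degeneration of $u'$ in $\cU$. This lift is constant in $U$, so it lies in $\cU'$.
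\end{proof}

\subsection{Proof of the existence results}\label{S:proof}

\begin{proof}[Proof of sufficiency in Theorems~\ref{T:A} and~\ref{T:B}]
First let $\cX$ be of finite presentation over a noetherian base, and assume (H1) or (H2). Every point specializes to a closed point, so finitely many of the morphisms from Proposition~\ref{P:shrink} cover $\cX$. Applying Proposition~\ref{P:glue} to their disjoint union, we obtain an adequate moduli space of finite type.

Now let $\cX$ be qcqs with affine stabilizers, and assume (H1). Write $\cX=\varprojlim\cX_\lambda$ over $\bZ$ as in Theorem~\ref{T:approx}. For large $\lambda$, the stack $\cX_\lambda$ has affine stabilizers, and it satisfies (H1) by Corollary~\ref{C:limit}. So it has an adequate moduli space. By (M3), so does $\cX$.

It remains to prove that the moduli space $X$ is separated if all modifications are elementary. As $X$ is quasi-separated, we may use the valuative criterion. Let $a,a'$ be two points of $X$ with values in a valuation ring that agree generically. The map $\cX\to X$ is quasi-compact, surjective and universally closed. So over some dominating valuation ring $V$ with algebraically closed fraction field, $a$ and $a'$ lift to a modification in $\cX$ with $V=W$. This comes from a map $\cZ\to\cX$ as in \eqref{E:Z}, and the two lifts come from sections of $\cZ\to\Spec V$. By (M4), $\cZ\to X$ factors through $\Spec V$. Hence $a=a'$.

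In the setting of Theorem~\ref{T:B}, $X$ is of finite type over $S$, so it suffices to test DVRs. The same argument with $\oST_{R'}$ shows that (S) implies that $X\to S$ is separated. The assertion about properness then follows from (M1).
\end{proof}

\section{Necessity of the criteria}

\begin{lem}\label{L:cover}
Let $\cX$ be quasi-separated with affine stabilizers and let $\cX\to X$ be an adequate moduli space. Let $\Spec V\to X$ be a morphism, where $V$ is a henselian local ring with algebraically closed residue field $\kappa$. Then there are an \'etale morphism $\cY=[\Spec A/\GL_n]\to\cX_V$ and an open substack $\cY'\subset\cY$ that is a gerbe over $\cX_V$.
\end{lem}

\begin{proof}
By (M2), $\cX_V$ is qcqs with a henselian local moduli space. Let $x$ be its closed point. By (M2) and (M3), the field $\kappa(x)$ is integral over $V$ and is the adequate moduli space of $\cG_x$. So $\kappa(x)=\kappa$, and $\cG_x=BG$ for a geometrically reductive group $G$ over $\kappa$.

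Write $\cX_V=\varprojlim\cX_\lambda$ over $V$ as in Theorem~\ref{T:approx}, and let $x_\lambda\in\cX_\lambda(\kappa)$ be the image of $x$. The groups $\Aut(x_\lambda)$ form a decreasing system of closed subgroups of an algebraic group, with intersection $G$. So they equal $G$ for large $\lambda$. Theorem~\ref{T:charts} then gives a quotient chart at $x_\lambda$. Its pull-back along the affine map $\cX_V\to\cX_\lambda$ is a quotient chart $\cY$ at $x$.

Factor it as $\cY\to\cU\to\cX_V$ by Lemma~\ref{L:rigidify}. By (M5), the section of $\cU$ over $\cG_x$ extends to a section $\cX_V\to\cU$, which is an open immersion. Take $\cY'=\cY\times_\cU\cX_V$.
\end{proof}

\begin{proof}[Proof of necessity in Theorems~\ref{T:A} and~\ref{T:B}]
Let $\pi\colon\cX\to X$ be an adequate moduli space, and consider a modification in $\cX$. We have $\pi\eta=(\pi\xi)_W$ in each of the following cases: the modification is inertial; it is isotrivial, since degenerations in $X$ are constant; or $X$ is separated. In these cases the modification lifts to $\cX_V$. The points $\xi$ and $\eta$ lift to the stack $\cY'$ of Lemma~\ref{L:cover}. Since $\cY'\to\cX_V$ is a gerbe and $K$ is algebraically closed, $\phi$ lifts as well. By Lemma~\ref{L:affine}(2), the modification is elementary.

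For Theorem~\ref{T:B} we may assume that $R$ is complete with algebraically closed residue field. The map from the punctured test stack to $X$ factors through $\Spec R$. This is clear for (I); it follows from separatedness for (S), and from (M4) for $(\Theta)$. Apply Lemma~\ref{L:cover} to $R$. The stack $\cY$ is $\Theta$-reductive and \textsf{S}-complete \cite[Props.~3.21, 3.44]{AHH}, so it suffices to lift the punctured map to $\cY'$. For (I) and (S) this is done as above, after a finite extension of $R$.

For $(\Theta)$, pull $\cY'$ back to an \'etale gerbe over $\Theta_{\bar K}$. Over $B\bG_m$ it has the form $BH$, where $H\to\bG_m$ is a finite \'etale surjection. The identity component of $H$ is isomorphic to $\bG_m$. So after a power map the gerbe has a section over $B\bG_m$. By \'etaleness this section extends to all infinitesimal neighborhoods. It then extends to $\Theta_{\bar K}$ by Tannaka duality (Theorem~\ref{T:tannaka}), because $\Theta_{\bar K}$ is coherently complete along $B\bG_m$ \cite[Thm.~1.3]{AHR20}. After a finite extension of $R$, this lift is defined over $K$ and is isomorphic over $\Spec K$ to a lift of the given $R$-point. This gives the required map $\Theta_R\smallsetminus0\to\cY'$.
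\end{proof}

\section{Unbounded stacks and applications}

\subsection{Stacks that are not quasi-compact}

\begin{proof}[Proof of Theorem~\ref{T:C}]
The additional condition is necessary, because $\pi$ is quasi-compact and degenerations stay in its fibers. The proofs of the necessity of the valuative conditions, and of separatedness, did not use that $\cX$ is quasi-compact. So it remains to construct $X$ from (H1) and the additional condition.

Call an open substack \emph{stable} if it contains all degenerations of its points. By Remark~\ref{R:universal} and Theorem~\ref{T:A}, a quasi-compact stable open substack has an adequate moduli space. In a stack with an adequate moduli space, a stable open substack contains every geometric fiber that it meets. By (M1) it is therefore the preimage of an open subspace. Hence these moduli spaces glue, and it suffices to show that every quasi-compact open $\cU$ lies in a quasi-compact stable open substack.

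Choose quasi-compact opens $\cU\subset\cU'\subset\cU''$, each containing the degenerations of the points of the previous one. By Remark~\ref{R:universal}, every isotrivial modification in $\cU''$ with $\xi$ in $\cU'$ is elementary in $\cU''$. Write $\cU''=\varprojlim\cX_\lambda$ over $\bZ$, in such a way that $\cU$ and $\cU'$ are pulled back from compatible opens $\cU_\lambda\subset\cU'_\lambda\subset\cX_\lambda$. Note that a degeneration is an isotrivial modification with $V=W$. Arguing with Proposition~\ref{P:ultra} as in Corollary~\ref{C:limit}, we find $\lambda$ such that
\begin{enumerate}
\item[(a)] all degenerations in $\cX_\lambda$ of points of $\cU_\lambda$ lie in $\cU'_\lambda$, and
\item[(b)] every isotrivial modification in $\cX_\lambda$ with $\xi$ in $\cU'_\lambda$ is elementary.
\end{enumerate}

Let $N\subset|\cU'_\lambda|$ be the set of points having a limit in $\cX_\lambda\smallsetminus\cU'_\lambda$. This set is constructible. Indeed, for a smooth affine presentation $Y\to\cX_\lambda$, the image of $Y\times_{\cX_\lambda}Y$ in $Y\times Y$ is constructible. The preimage of $N$ is the locus of points over $\cU'_\lambda$ where the closure of the fiber of this image meets a fixed closed set. Closure commutes with passage to fibers over a dense open subset of any integral base \cite[IV.9.5.3]{EGA}, so noetherian induction applies.

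The set $N$ is also stable under specialization in $\cU'_\lambda$. Indeed, by Example~\ref{E:composite}, any such specialization of a point of $N$ is the point $\xi(0)$ of an isotrivial modification whose $\eta$ does not map into $\cU'_\lambda$. By (b) and Remark~\ref{R:universal}, $\xi(0)\in N$.

Thus $\cU'_\lambda\smallsetminus N$ is open. It contains $\cU_\lambda$ by (a), and it is stable in $\cX_\lambda$ because a limit of a limit is a limit. Its preimage in $\cU''$ is quasi-compact and contains $\cU$. It is stable in $\cX$, since degenerations of points of $\cU'$ lie in $\cU''$.
\end{proof}

\subsection{Application: Approximation and descent}

\begin{cor}\label{C:approx}
Let $\cX=\varprojlim\cX_\lambda$ have affine stabilizers, where the $\cX_\lambda$ are of finite presentation over $\bZ$ and the transition maps are affine. Then $\cX$ has an adequate moduli space (resp.\ a separated one) if and only if $\cX_\lambda$ does for large $\lambda$.
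\end{cor}

\begin{proof}
Combine Theorems~\ref{T:A} and~\ref{T:approx}, Corollary~\ref{C:limit} and (M3).
\end{proof}

For good moduli spaces, approximation results of this kind are in \cite{AHR,Ryd23}. The next corollary is an analog of Chevalley's theorem. Related statements for stacks of finite type appear in \cite{AFS,DHSTV}.

\begin{cor}\label{C:chevalley}
Let $\cY\to\cX$ be an integral surjection of qcqs stacks with affine stabilizers. Then $\cX$ has a separated adequate moduli space if and only if $\cY$ does.
\end{cor}

\begin{proof}
One direction is (M3). For the other, consider a modification in $\cX$. Its $K$-point lifts to $\cY$, and by integrality the lift extends over both $V$ and $W$. So the modification comes from $\cY$ and is elementary. Now apply Theorem~\ref{T:A}.
\end{proof}

\appendix

\section{Quotient charts in positive residue characteristic}\label{S:app}

We prove Theorem~\ref{T:charts} when $\kappa(s)$ has characteristic $p>0$. The outline is that of \cite{AHR20,AHR}. Exactness of invariants is replaced by a vanishing theorem for Steinberg modules. Recall that a noetherian stack $\cY$ is \emph{coherently complete} along a closed substack with infinitesimal neighborhoods $\cY_n$ if $\Coh(\cY)\simeq\varprojlim\Coh(\cY_n)$. We use two known results.

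\begin{thm}[{\cite[Thm.~1.1]{HR19}; see \cite[\S1]{AHR}}]\label{T:tannaka}
Let $\cY$ be excellent and coherently complete, and let $\cX$ be noetherian with affine stabilizers. Then $\operatorname{Hom}(\cY,\cX)\simeq\varprojlim\operatorname{Hom}(\cY_n,\cX)$.
\end{thm}

\begin{thm}[{\cite[Thm.~A.14]{AHR20}}]\label{T:artin}
Let $\cX$ be of finite presentation over an excellent ring $\Lambda$. Let $\widehat\cY=[\Spec\widehat A/\SL_d]$ be of finite type over a noetherian $\Lambda$-algebra, with a $\Lambda$-morphism to $\cX$ and a closed point whose residual gerbe is of finite type over $\Lambda$. Then there is a stack $\cY=[\Spec A/\SL_d]$ of finite type over $\Lambda$, with a morphism to $\cX$ and a closed point, such that $\cY_1\simeq\widehat\cY_1$ over $\cX$ and the associated graded algebras at the two points are isomorphic.
\end{thm}

\subsection{A vanishing theorem}
Let $G=\SL_d$, and let $\nabla(\lambda)$ be the dual Weyl module over $\bZ$ of highest weight $\lambda$. Put $\St_r=\nabla((p^r-1)\rho)$ and $E_r=\End(\St_r)$, where $\rho$ is half the sum of the positive roots. In characteristic $p$, the Steinberg module $\St_r$ is self-dual and is injective for the Frobenius kernel $G_r$. Moreover $\St_r\simeq\St_s\otimes\St_{r-s}^{(s)}$ for $s\leq r$ \cite[II.3, II.10]{Jantzen}. All algebras and modules below carry compatible actions of $G$.

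\begin{prop}\label{P:vanish}
Let $A$ be a finitely generated algebra over a field of characteristic $p$, and let $M$ be a finite $A$-module. Then for $r\gg0$ we have $H^i(G,E_r\otimes M)=0$ for all $i>0$.
\end{prop}

\begin{proof}
We may assume that the field is algebraically closed. If $A$ has a good filtration, then $M\otimes\nabla(m\rho)\otimes\nabla(m\rho)$ has a good filtration for $m\gg0$ by \cite[Prop.~1.4]{vdK}. It is thus acyclic, which proves this case.

In general we use the Grosshans filtration, an exhaustive increasing filtration that is bounded below; see \cite[\S6.3]{vdK12}. The algebra $\gr A$ is finitely generated. It embeds in a finitely generated algebra $H$ with a good filtration, and it contains all $p^s$th powers of elements of $H$ for some $s$. Applying finite generation to the square-zero extension $A\oplus M$ shows that $\gr M$ is finite over $\gr A$. Hence $\gr M$ is finite over the Frobenius twist $H^{(s)}$, via the relative Frobenius $H^{(s)}\to\gr A\subset H$.

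The group $G_s$ acts trivially on $H^{(s)}$, so $M'=(E_s\otimes\gr M)^{G_s}$ is a finite $H^{(s)}$-module. As a module for $G/G_s\simeq G$, the algebra $H^{(s)}$ has a good filtration. Since $E_s\otimes\gr M$ is $G_s$-injective, the Hochschild--Serre spectral sequence gives
\[
H^i(G,E_r\otimes\gr M)=H^i(G/G_s,E_{r-s}\otimes M').
\]
By the first case this vanishes for $i>0$ and $r\gg0$. The same then holds for $M$.
\end{proof}

By a \emph{lattice} we mean a representation of $G$ on a finite free $\bZ$-module. Any finite subset of a $G$-module lies in the image of a lattice.

\begin{cor}\label{C:lifting}
Let $A_0\leftarrow A_1\leftarrow\cdots$ be an adic system of noetherian algebras, with $A_0$ finitely generated over a field of characteristic $p$. Let $(M_n)$ be an adic system of finite modules. For any map $F\to M_j$ from a lattice, there is a surjection of lattices $F'\to F$ such that $F'\to M_j$ lifts compatibly to all $M_n$.
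\end{cor}

\begin{proof}
Take $F'=E_r\otimes F$, mapping to $F$ by the trace. The obstructions lie in $H^1(G,E_r\otimes F^\vee\otimes\bigoplus_n\ker(M_n\to M_{n-1}))$. The direct sum is a finite module over the associated graded algebra of $(A_n)$, so this group vanishes for $r\gg0$.
\end{proof}

\subsection{Coherent completeness}

\begin{prop}\label{P:complete}
Let $(R,\fm)$ be a complete noetherian local ring of residue characteristic $p$. Let $P$ be a finitely generated $R$-algebra with $P^G=R$, and let $J\subset P$ be an invariant ideal with $J\cap R=\fm$. Then $[\Spec P/G]$ is coherently complete along $J$.
\end{prop}

\begin{proof}
Let $M$ be a finite $P$-module. The $R$-algebra $C=\bigoplus_n(J^n)^G$ is finitely generated \cite{FvdK}, and $\bigoplus_nH^i(G,J^nM)$ is a finite $C$-module for each $i$ \cite[\S10]{vdK}. Homogeneous elements of positive degree in $C$ lie in $\fm$ when regarded as elements of $R$. So for given $n$ and $c$,
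\[
\operatorname{im}\bigl(H^i(G,J^{n'}M)\to H^i(G,J^nM)\bigr)\subset\fm^cH^i(G,J^nM)\qquad(n'\gg0).
\]
For $i=0$, this shows that the submodules $(J^nM)^G$ define the $\fm$-adic topology on the finite $R$-module $M^G$. For $i=1$, together with Krull's intersection theorem, it shows that $\varprojlim H^1(G,J^nM)=0$. The exact sequences
\[
0\to M^G/(J^nM)^G\to(M/J^nM)^G\to H^1(G,J^nM)
\]
now give $M^G=\varprojlim(M/J^nM)^G$. Every finite module has a presentation by modules $F\otimes P$ with $F$ a lattice, so completion is fully faithful.

By Corollary~\ref{C:lifting} and Nakayama's lemma, every adic system is a quotient of the completion of some $F\otimes P$. The same applies to the kernel in the abelian category of adic systems. The resulting presentation is algebraic by full faithfulness, so completion is essentially surjective.
\end{proof}

\subsection{Proof of Theorem~\ref{T:charts}}
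Passing to an \'etale neighborhood of $s$ with the same residue field, we may assume that $S$ is affine. The stack $\cX$ and the immersion $\cG_x\to\cX_s$ descend to a base of finite type over $\bZ$, and by Theorem~\ref{T:approx} we can keep the stabilizers affine. Charts spread out from local rings. We may thus assume that $S=\Spec\Lambda$ is excellent and local with closed point $s$. After shrinking $\cX$, the point $x$ is closed. Let $\cI$ be the ideal of $\cG_x$ and put $\cX_n=V(\cI^{n+1})$.

The gerbe $\cX_0$ has a faithful vector bundle: push one forward from a finite field extension that makes the gerbe neutral. Its frame bundle is affine by geometric reductivity. So there is an affine morphism $\cX_0\to B\SL_m$ for some $m$. Let $\mathcal V$ be the pull-back of the faithful representation $\St_r\otimes(\bZ\oplus\bZ^m)$. By Proposition~\ref{P:vanish}, for $r\gg0$ we have
\[
H^2\Bigl(\cX_0,\End(\mathcal V)\otimes\bigoplus_n\cI^n/\cI^{n+1}\Bigr)=0.
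\]
So $\mathcal V$ lifts compatibly to all $\cX_n$. Adding the inverse of the determinant gives compatible morphisms $\cX_n\to BG$, where $G=\SL_d$ and $d=\operatorname{rk}\mathcal V+1$. These are affine for $n=0$, hence for all $n$. Thus $\cX_n=[\Spec A_n/G]$.

By Corollary~\ref{C:lifting}, there are a lattice $F$ and compatible maps $F\to A_n$ such that the image of $F$ generates $A_1$ as a $\Lambda$-algebra. Then $Q=\Lambda\otimes\Sym F$ surjects onto every $A_n$. Let $J=\ker(Q\to A_0)$. Let $R$ be the completion of the finitely generated $\Lambda$-algebra $Q^G$ at the maximal ideal $J^G$, and put $P=Q\otimes_{Q^G}R$. Then $P^G=R$ by flatness, and $P/J^nP=Q/J^n$. By Proposition~\ref{P:complete}, the quotients $A_n$ come from a closed substack $\widehat\cY\subset[\Spec P/G]$. This substack is excellent and coherently complete, and $\widehat\cY_n=\cX_n$.

Theorem~\ref{T:tannaka} gives a morphism $\widehat\cY\to\cX$ extending the inclusions of the $\cX_n$. Theorem~\ref{T:artin} then gives a morphism $(\cY,y)\to(\cX,x)$ of finite type with $\cY=[\Spec A/G]$. It induces an isomorphism $\cY_1\simeq\cX_1$, so it is surjective on associated graded algebras. In each degree this is a surjection between isomorphic coherent sheaves, hence an isomorphism. Thus $\cY_n\simeq\cX_n$ for all $n$, and $\cY\to\cX$ is \'etale near $y$. By (M1), it becomes \'etale after inverting an invariant function that does not vanish at $y$. Since $B\SL_d\to B\GL_d$ is affine, the result is a quotient chart at $x$. \qed

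\begin{thebibliography}{DHSTV26}
\bibitem[Alp13]{Alp13} J.~Alper, \emph{Good moduli spaces for Artin stacks}, Ann. Inst. Fourier 63 (2013).
\bibitem[Alp14]{Alp14} J.~Alper, \emph{Adequate moduli spaces and geometrically reductive group schemes}, Algebr. Geom. 1 (2014).
\bibitem[AFS17]{AFS} J.~Alper, M.~Fedorchuk, D.~I.~Smyth, \emph{Second flip in the Hassett--Keel program: existence of good moduli spaces}, Compos. Math. 153 (2017).
\bibitem[AHHR24]{AHHR} J.~Alper, J.~Hall, D.~Halpern-Leistner, D.~Rydh, \emph{Artin algebraization for pairs with applications to the local structure of stacks and Ferrand pushouts}, Forum Math. Sigma 12 (2024).
\bibitem[AHR19]{AHR} J.~Alper, J.~Hall, D.~Rydh, \emph{The \'etale local structure of algebraic stacks}, arXiv:1912.06162.
\bibitem[AHR20]{AHR20} J.~Alper, J.~Hall, D.~Rydh, \emph{A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. 191 (2020); arXiv:1504.06467.
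\bibitem[AH26]{AH26} J.~Alper, D.~Halpern-Leistner, \emph{The intrinsic approach to moduli theory}, arXiv:2603.21412.
\bibitem[AHH21]{AHH21} J.~Alper, D.~Halpern-Leistner, J.~Heinloth, \emph{Cartan--Iwahori--Matsumoto decompositions for reductive groups}, Pure Appl. Math. Q. 17 (2021).
\bibitem[AHH23]{AHH} J.~Alper, D.~Halpern-Leistner, J.~Heinloth, \emph{Existence of moduli spaces for algebraic stacks}, Invent. Math. 234 (2023).
\bibitem[BM21]{BM} B.~Bhatt, A.~Mathew, \emph{The arc-topology}, Duke Math. J. 170 (2021).
\bibitem[Con05]{Con} B.~Conrad, \emph{The Keel--Mori theorem via stacks}, preprint, 2005.
\bibitem[DHSTV26]{DHSTV} J.~Dai, D.~Halpern-Leistner, M.~Sun, N.~Tang, J.~Veliz, \emph{Proper moduli spaces of isolated non-normal singularities}, arXiv:2608.27403.
\bibitem[EGA]{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique}, Publ. Math. IH\'ES (1960--67).
\bibitem[FvdK10]{FvdK} V.~Franjou, W.~van der Kallen, \emph{Power reductivity over an arbitrary base}, Doc. Math., Extra Vol. Suslin (2010).
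\bibitem[HR15]{HR15} J.~Hall, D.~Rydh, \emph{Algebraic groups and compact generation of their derived categories of representations}, Indiana Univ. Math. J. 64 (2015).
\bibitem[HR19]{HR19} J.~Hall, D.~Rydh, \emph{Coherent Tannaka duality and algebraicity of Hom-stacks}, Algebra Number Theory 13 (2019).
\bibitem[Jan03]{Jantzen} J.~C.~Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.
\bibitem[KM97]{KM} S.~Keel, S.~Mori, \emph{Quotients by groupoids}, Ann. of Math. 145 (1997).
\bibitem[Kem78]{Kempf} G.~Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978).
\bibitem[Ryd11]{Ryd11} D.~Rydh, \emph{\'Etale d\'evissage, descent and pushouts of stacks}, J. Algebra 331 (2011).
\bibitem[Ryd13]{Ryd13} D.~Rydh, \emph{Existence and properties of geometric quotients}, J. Algebraic Geom. 22 (2013).
\bibitem[Ryd23]{Ryd23} D.~Rydh, \emph{Absolute noetherian approximation of algebraic stacks}, arXiv:2311.09208.
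\bibitem[Stacks]{Stacks} The Stacks Project Authors, \emph{The Stacks Project}.
\bibitem[vdK11]{vdK} W.~van der Kallen, \emph{Good Grosshans filtration in a family}, arXiv:1109.5822.
\bibitem[vdK12]{vdK12} W.~van der Kallen, \emph{Lectures on bifunctors and finite generation of rational cohomology algebras}, arXiv:1208.3097.
\end{thebibliography}

\end{document}
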